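# The Exact Threshold for Convex Recovery via Permuted Fourier Measurements

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convex programs recover structured signals, such as mixtures of sinusoids with off-grid frequencies, from few linear measurements. For Gaussian measurements the number required is known exactly: it is the statistical dimension of a descent cone. For measurements computed by a fast transform, guarantees for general regularizers lose constant or logarithmic factors. We consider two randomly modulated Fourier or Hadamard transforms with one random permutation between them, followed by subsampling. We prove that this matrix has the Gaussian threshold for *every* convex regularizer and *every* signal, provided the undersampling factor is at most polylogarithmic. Above the threshold recovery is exact and robust to noise, and below it recovery fails. For $S$ well separated sinusoids of length $L$ with arbitrary amplitudes, the threshold is $(1+o(1))S\log(L/S)$. The permutation is essential: no fixed number of randomly signed Hadamard transforms has the Gaussian threshold for all cones.

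## 1 Introduction

Signals in radar, imaging and localization are often sums of a few atoms from a continuously indexed dictionary. When the atoms are sinusoids with separated frequencies, a convex program recovers the sum from equispaced samples [CF] or from a random subset of them [TBSR].

Heckel and Soltanolkotabi [HS] extended this theory to general linear measurements. For $S$ separated sinusoids of length $L$, they require order $S\log L$ Gaussian measurements. For a subsampled orthogonal matrix with random signs (SORS), which can be applied in time $O(L\log L)$, they require order $S\log^4L$. This leaves open how many measurements the program really needs, and whether fast matrices need more than Gaussian ones.

For Gaussian matrices, any convex recovery program passes from failure to success at the statistical dimension of its descent cone [CRPW, ALMT]. Donoho and Tanner [DT] observed the Gaussian transition of $\ell_1$-minimization for many other matrices, and asked which ensembles share it. For independent entries, universality was proved in [BLM] for the $\ell_1$-norm and in [OT] for general cones.

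Less is known for fast transforms. The general guarantee of [ORS] loses logarithmic factors. Bounds without logarithms are available in special cases, such as subspaces [Y] and $\ell_1$-minimization on random supports [C+]. The universality theorems of [DSL, WZF, GJKP] concern a fixed number of iterations with coordinatewise nonlinearities, and [DSL] also treats separable regularizers under strong convexity. The non-separable theory of [LWF] requires independent entries. None of these results locates the threshold for exact recovery by an atomic norm.

In this paper we locate that threshold, for all convex regularizers at once.

### 1.1 The recovery problem

We observe $y=Az\in\mathbb F^M$, where $z\in\mathbb F^n$ and $\mathbb F$ is $\mathbb R$ or $\mathbb C$. In generalized line spectral estimation, $n=L=2N+1$ and
$$z=\sum_{k=1}^S b_kf(\nu_k),\qquad f(\nu)=(e^{2\pi ip\nu})_{p=-N}^N, \tag{1}$$
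with unknown $b_k\in\mathbb C\setminus\{0\}$ and $\nu_k\in[0,1)$. In $d$ dimensions, $p$ and $\nu$ are vectors and $n=L^d$.

### 1.2 Which signals?

The signal is arbitrary, but fixed before the matrix is drawn. The main theorem assumes neither random signs nor a minimum separation. The effect of close frequencies is contained in the statistical dimension. We use separation only to evaluate this quantity.

### 1.3 Which measurements?

Let $U$ be the unitary Fourier matrix of an abelian group of order $n$. If $\mathbb F=\mathbb R$, the group is $\mathbb Z_2^k$, so that $U$ is the Walsh–Hadamard matrix. Let $\mathbb T=\{\omega\in\mathbb F:|\omega|=1\}$. We study
$$A=R_\Omega\,UD\,\Pi\,UD'. \tag{2}$$
Here $D,D'$ are diagonal with i.i.d. uniform entries in $\mathbb T$, $\Pi$ is a uniform permutation matrix, and $R_\Omega$ restricts to a uniform set $\Omega$ of $M$ coordinates. All factors are independent. Both $A$ and $A^*$ can be applied in time $O(n\log n)$.

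Similar scrambled transforms are used in practice [DGNT], and they imitate Haar matrices in free probability [AF].

### 1.4 Outline

Section 2 describes the convex program and Section 3 states the results. Sections 4–6 contain the proofs. The main technical lemma is proved in the appendices.

### 1.5 Notation

We write $\langle x,y\rangle=\operatorname{Re}x^*y$, $\|x\|=\|x\|_2$ and $\ell=\log n$. The vector $g$ is standard Gaussian with $\mathbb E|g_j|^2=1$. Complex Gaussians are always circular. The Gaussian width of a set is $w(\mathcal X)=\mathbb E\sup_{x\in\mathcal X}\langle g,x\rangle$.

For a closed convex cone $\mathcal C$, let $P_{\mathcal C}$ be the nearest-point projection and $\mathcal C^\circ$ the polar cone. The statistical dimension is
$$\delta(\mathcal C)=\mathbb E\|P_{\mathcal C}g\|^2=\mathbb E\operatorname{dist}^2(g,\mathcal C^\circ)=n-\delta(\mathcal C^\circ).$$

"With high probability" means with probability $1-o(1)$ as $n\to\infty$, uniformly in the group, the cone and $M$. Constants $c,c'$ may depend on the fixed parameters and may change between occurrences.

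## 2 Recovery via convex optimization

Given a convex function $\mathcal R:\mathbb F^n\to\mathbb R$ and a noise level $\sigma\ge0$, we solve
$$\underset{\tilde z}{\text{minimize}}\ \ \mathcal R(\tilde z)\quad\text{subject to}\quad\|y-A\tilde z\|\le\sigma. \tag{3}$$
For line spectra in any dimension, $\mathcal R$ is the atomic norm
$$\|z\|_{\mathcal A}=\inf\Big\{\sum_k|b_k|:z=\sum_kb_kf(\nu_k)\Big\}.$$
Restricting the frequencies to a fine grid gives another choice of $\mathcal R$.

We assume that $z$ is not a global minimizer of $\mathcal R$. Its *descent cone* is the closed cone generated by $\{h:\mathcal R(z+h)\le\mathcal R(z)\}$. The polar of this cone is generated by the subgradients of $\mathcal R$ at $z$.

## 3 Main results

### 3.1 Permuted Fourier matrices

**Theorem 1.** *Fix $\varepsilon\in(0,1)$ and $b\ge1$. There is a constant $B$ with the following property. Let $\mathcal C\subset\mathbb F^n$ be any closed convex cone, let $A$ be as in (2), and put*
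$$\delta=\delta(\mathcal C),\qquad \Delta=\varepsilon\min(\delta,n-\delta)+n\ell^{-b}.$$

*(i) If $M\ge\delta+\Delta$, then with high probability $\|Ah\|\ge\ell^{-B}\|h\|$ for all $h\in\mathcal C$.*

*(ii) If $M\le\delta-\Delta$, then with high probability $\mathcal C^\circ\cap\operatorname{range}A^*=\{0\}$ and $\mathcal C\cap\ker A\ne\{0\}$.*

Apply the theorem to the descent cone. In case (i), whenever $\|y-Az\|\le\sigma$, every solution of (3) is within $2\ell^B\sigma$ of $z$. In particular, recovery without noise is exact. In case (ii), no subgradient lies in $\operatorname{range}A^*$, so $z$ does not solve the noiseless program.

The threshold is the one found for Gaussian matrices in [ALMT], with a complex measurement counting as two real ones.

### 3.2 Line spectra

For well separated frequencies the threshold is explicit. Distances between frequencies are measured on the circle.

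**Theorem 2.** *For every $\varepsilon\in(0,1)$ there is a $\lambda$ with the following property. Let $z$ be as in (1), with $S\le L/\lambda$ and $|\nu_k-\nu_{k'}|\ge\lambda/L$ for $k\ne k'$. Then the descent cone of the atomic norm at $z$ obeys*
$$|\delta(\mathcal C)-S\log(L/S)|\le\varepsilon S\log(L/S).$$
*Suppose also that $S\ge L/\log^bL$ for a fixed $b$. With high probability, noiseless atomic norm minimization with the matrix (2) recovers $z$ if $M\ge(1+4\varepsilon)S\log(L/S)$, and fails if $M\le(1-4\varepsilon)S\log(L/S)$.*

### 3.3 Matrices with few random bits

Without the permutation, Theorem 1 is false.

**Theorem 3.** *For every $K>0$ and $\rho\in(0,1)$ there is a $c>0$ with the following property. Let $A$ be a random real $\lfloor\rho n\rfloor\times n$ matrix whose kernel takes at most $e^{Kn}$ values. For large $n$ there is a closed convex cone with $\delta(\mathcal C)\le(\rho-c)n$ such that $\mathcal C\cap\ker A\ne\{0\}$ with high probability.*

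This applies to SORS matrices, and to $R_\Omega UD_1\cdots UD_k$ with random signs and any fixed $k$. Universality over all cones therefore needs a superlinear number of random bits, which the permutation supplies.

Our results have three limitations. They are asymptotic. Theorem 1 determines the threshold to leading order only when $\delta\ge n/\ell^{O(1)}$. They also do not cover the radar matrices of [HS].

## 4 Proof of Theorem 1

We reveal the rows in two batches. The first leaves only a set of small Gaussian width in the cone, and the second removes that set.

### 4.1 Reductions and key lemmas

We begin with (i). The vector $\mathbb EP_{\mathcal C}g$ has norm at most $\sqrt n$. By Hoeffding's inequality, its image under $UD'$ has entries bounded by $\ell$ with high probability. Condition on $D'$ and replace $\mathcal C$ by $UD'\mathcal C$. We may then assume
$$\|\mathbb EP_{\mathcal C}g\|_\infty\le\ell,\qquad A=R_\Omega UV,\qquad V=D\Pi. \tag{4}$$

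Put $\alpha=\delta/n$, $\theta=\Delta/n$ and $\rho=\alpha+\theta/4$. Then $\ell^{-b}\le\theta\le1-\alpha$. Let $r_p$ be i.i.d. real standard Gaussians with distribution function $\Phi$, and set
$$\Omega_1=\{p:\Phi(r_p)\le\alpha+\theta/2\}.$$
Let $\Omega_2$ contain each index independently with probability $\theta/4$. With high probability $|\Omega_1\cup\Omega_2|\le M$. By exchangeability we may couple the sets so that $\Omega\supset\Omega_1\cup\Omega_2$ on this event.

Choose a smooth $\beta:\mathbb R\to[0,1]$ that vanishes where $\Phi>\alpha+\theta/2$, with $\mathbb E\beta(r_p)=\rho$ and $|\beta'|\le c/\theta$. Define
$$\xi_p=1-\beta(r_p)/\rho,\qquad Q=U^*\operatorname{diag}(\xi)U.$$
The $\xi_p$ are centered, with variance $v\le(1-\rho)/\rho$. Since $\rho(1-\alpha)\le\theta/\varepsilon+\theta/4$,
$$\frac{v\alpha}{1-\alpha}\le1-\frac{\rho-\alpha}{\rho(1-\alpha)}\le1-\frac\varepsilon5. \tag{5}$$

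Let $\eta=\ell^{-B}$. The directions that survive the first batch form the set
$$\mathcal K=\{h\in\mathcal C:\|h\|=1,\ \|R_{\Omega_1}UVh\|\le\eta\}.$$
Because $\xi_p=1$ outside $\Omega_1$,
$$\|V^*QVh-h\|\le\eta/\rho\qquad(h\in\mathcal K). \tag{6}$$

The following two lemmas hold for every fixed $B>b$, with constants $c_1,c_2$ that do not depend on $B$.

**Lemma 1.** *With high probability, $w(\mathcal K\cup\{0\})\le\ell^{c_1}\eta\sqrt n$.*

**Lemma 2.** *With high probability, $\|UVh\|_1\ge\ell^{-c_2}\sqrt n$ for all $h\in\mathcal K$.*

Lemma 1 is the main technical result and is proved in the appendices. Both proofs use concentration for permutations.

**Lemma 3.** *Let $V$ be a uniform permutation matrix of size at most $n$, with or without independent uniform phases. Let $n^{-1/4}\le u=o(1)$, and let $\mathcal E$ be a closed set of probability at least $e^{-u^3n}$. With probability at least $1-e^{-u^3n}$, $V$ differs from a member of $\mathcal E$ in at most $un$ columns.*

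*Proof.* Revealing the columns one at a time gives a martingale with bounded increments [Ma]. The Hamming distance to $\mathcal E$ therefore deviates from its mean by $t$ with probability at most $2e^{-ct^2/n}$. Its mean is consequently $O(u^{3/2}n)$, and the claim follows. ∎

### 4.2 Completing the proof

Condition on $\Omega_1$ and $V$ satisfying Lemmas 1 and 2. Write $a_p(h)=|\operatorname{Re}(UVh)_p|+|\operatorname{Im}(UVh)_p|$. Symmetrization, contraction and comparison of signs with Gaussians [LT] give
$$\mathbb E\sup_{h\in\mathcal K\cup\{0\}}\Big|\sum_p(\mathbf 1_{p\in\Omega_2}-\theta/4)\,a_p(h)\Big|\le c\,w(\mathcal K\cup\{0\}).$$
Take $B=c_1+c_2+b+1$. By Markov's inequality, with high probability every $h\in\mathcal K$ obeys
$$\|R_{\Omega_2}UVh\|\ge n^{-1/2}\|R_{\Omega_2}UVh\|_1\ge\theta\ell^{-c_2}/8\ge\eta.$$
Unit vectors in $\mathcal C\setminus\mathcal K$ obey $\|Ah\|\ge\eta$ by definition. This proves (i).

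For (ii), apply (i) to $\mathcal C^\circ$ and the $n-M$ rows outside $\Omega$. The kernel of these rows is $\operatorname{range}A^*$, so $\mathcal C^\circ\cap\operatorname{range}A^*=\{0\}$. Taking polars gives $\mathcal C+\ker A=\mathbb F^n$.

Suppose that $\mathcal C\cap\ker A=\{0\}$. For each $h\in\mathcal C$ there is an $h'\in\mathcal C$ with $h+h'\in\ker A$, and this forces $h'=-h$. Thus $\mathcal C$ is a real subspace complementary to $\ker A$. Then $\delta=M$, a contradiction. ∎

### 4.3 Proof of Lemma 2

Rudelson and Vershynin [RV] show that rows of $U$ sampled at rate $\rho_1$ and scaled by $\rho_1^{-1/2}$ have restricted isometry constant $o(1)$ of order $s$, with high probability, if $s\ell^4=o(\rho_1n)$. Take $\rho_1=\alpha+\theta/2$ and $s=\lfloor n\ell^{-b-5}\rfloor$. The robust null space property [FR, Thm. 6.13] gives, for all $x$,
$$\|x\|\le c\|x\|_1/\sqrt s+c\rho_1^{-1/2}\|R_{\Omega_1}Ux\|.$$
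Hence $\|h\|_1\ge\sigma\sqrt n$ on $\mathcal K$, where in this subsection $\sigma=\ell^{-b-3}$. Put
$$\sigma_1=\frac{\sigma^2}{2\ell},\qquad \kappa=\frac{\sigma_1^2\sigma}4,\qquad u=\frac{\kappa^2}{64},\qquad\lambda=\frac{u^2\kappa}{\ell^2},$$
$$\mathcal X=\{x:\|x\|\le\sigma\sqrt n,\ \|x\|_1\ge\sigma^2n,\ \|Ux\|_1\le\lambda n\}.$$
If $h\in\mathcal K$ and $\|UVh\|_1\le\lambda\sqrt n$, then $\sigma\sqrt n\,Vh\in\mathcal X$. It suffices to show that $V^*\mathcal X$ misses $\mathcal C$ with high probability.

Let $G(x)=\mathbb E\operatorname{dist}(g+x,\mathcal C)$, $m=\nabla G(0)$ and $\bar G(x)=G(x)-G(0)-\langle m,x\rangle$. The function $\bar G$ is nonnegative, convex and 2-Lipschitz. Moreover, $G(0)\ge\sqrt{n-\delta}-1\ge10\sigma\sqrt n$.

On $\mathcal C$ we have $G\le G(0)$. Hoeffding's inequality gives $\|UVm\|_\infty\le\ell/\sqrt n$ with high probability. On that event,
$$\bar G(V^*x)\le\lambda\ell\sqrt n\qquad\text{if }x\in\mathcal X\text{ and }V^*x\in\mathcal C. \tag{7}$$

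We now bound $\bar G$ from below. Fix $x\in\mathcal X$ and write $V^*x=y+x'$, where $y$ holds the entries of modulus greater than 2. Condition on $y$, and let $I$ be the complement of its support. Then $|I^c|\le\sigma^2n/4$ and $\|x'\|_1\ge\sigma^2n/2$. Since $\mathbb Ex'=0$ and $\bar G(y)\ge0$,
$$\mathbb E\bar G(y+x')\ge\mathbb EG(y+x')-G(y).$$

By Jensen's inequality over the permutation, replacing the moduli of $x'$ by their average cannot increase the right side. This average is at least $\ell\sigma_1$. After averaging over phases, $G$ is nondecreasing in each modulus. The right side is therefore at least $\mathbb EG(y+\sigma_1g'_I)-G(y)-o(1)$, where $g'$ is an independent standard Gaussian vector.

The function $k(t)=\mathbb E\operatorname{dist}(y+g_{I^c}+tg_I,\mathcal C)$ is convex, and
$$k(1)-k(0)\ge G(0)-2\|y\|-\sqrt{|I^c|}\ge7\sigma\sqrt n.$$
It follows that
$$\mathbb E\bar G(y+x')\ge k\Big(\sqrt{1+\sigma_1^2}\Big)-k(1)-o(1)\ge8\kappa\sqrt n.$$

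Changing $un$ entries of $x'$ changes $\bar G$ by at most $\kappa\sqrt n$. If $\bar G(y+x')\le4\kappa\sqrt n$ had probability at least $e^{-u^3n}$, Lemma 3 would bound the mean by $5\kappa\sqrt n+o(1)$. So this probability is less than $e^{-u^3n}$.

Finally, $w(\mathcal X)\le\lambda n\ell$. By Sudakov's inequality, $\mathcal X$ has a $\kappa\sqrt n$-net of logarithmic size $O(\lambda^2\ell^2n/\kappa^2)=o(u^3n)$. A union bound shows that, with high probability, $\bar G(V^*x)\ge2\kappa\sqrt n$ throughout $\mathcal X$. In view of (7), $V^*\mathcal X$ misses $\mathcal C$. ∎

## 5 Proof of Theorem 2

Fix a small constant $\eta>0$. Constants in this section depend on $\eta$, and $\lambda$ is large in terms of $\eta$. Put $u_k=b_k/|b_k|$ and $\hat q(\nu)=f(\nu)^*q/\sqrt L$.

We use the large sieve [MV] and its dual. For points separated by $a/L$, it states that $\sum|\hat q(\nu)|^2\le(1+1/a)\|q\|^2$.

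**A certificate.** We follow the interpolation scheme of [CF] with a nearly flat kernel. Sample a smooth, even, nonnegative bump on $(-1/2,1/2)$ at the points $p/L$ and normalize. For a suitable bump this gives weights $k_p\le(1+\eta)/L$ with sum one.

Let $K(x)=\sum_pk_pe^{-2\pi ipx/L}$. For $|x|\le L/2$, summation by parts shows that $K$ and its first three derivatives are $O((1+x^2)^{-1})$. As $L\to\infty$, $K$ converges smoothly on compact sets to the characteristic function of a density. Hence $K''(0)\le-c$ and $|K(x)|\le1-c\min(1,x^2)$.

Choose
$$\hat q_0(\nu)=\sum_k\big[\alpha_kK(L(\nu-\nu_k))+\beta_kK'(L(\nu-\nu_k))\big]$$
with value $u_k$ and derivative zero at each $\nu_k$. The linear system is diagonally dominant, and gives $\alpha_k=u_k+O(\lambda^{-2})$ and $\beta_k=O(\lambda^{-2})$. The dual large sieve yields $\|q_0\|\le(1+2\eta)\sqrt S$.

Let $x$ be $L$ times the distance from $\nu$ to the nearest frequency $\nu_k$. Then $\hat q_0(\nu)-u_kK(x)=O(\lambda^{-2}\min(1,x^2))$. Thus there are constants $c_0,R>0$ with
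$$|\hat q_0(\nu)|\le1-c_0\min(1,x^2),\qquad|\hat q_0(\nu)|\le\eta\quad\text{for }x\ge R.$$
In particular $\|z\|_{\mathcal A}=\sum|b_k|$, and
$$\mathcal C^\circ=\{q:\text{for some }\tau\ge0,\ |\hat q|\le\tau\text{ and }\hat q(\nu_k)=\tau u_k\text{ for all }k\}.$$

**Upper bound.** Choose a constant $m\ge2$ with $(\pi x)^m/m!\le c_0\min(1,x^2)$ on $[0,R]$. Let $E$ be the space of vectors $q$ for which $\hat q$ vanishes to order $m$ at every $\nu_k$. Its codimension is at most $mS$. Put
$$t=\sqrt{\log(L/S)},\qquad\tau=t/(1-\eta)^2,\qquad\mathcal P=\{q\in E:|\hat q|\le(1-\eta)\tau\}.$$
Bernstein's polynomial inequality and Taylor's formula give $\tau q_0+\mathcal P\subset\mathcal C^\circ$.

Discretize $\nu$ and the phase $\omega$. By Bernstein's inequality, membership of $q\in E$ in $\mathcal P$ follows from $cL$ constraints $|\operatorname{Re}(\omega\hat q(\nu))|\le t$. A standard Gaussian vector in $E$ violates each with probability at most $e^{-t^2}=S/L$.

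By Šidák's inequality [Si], $\mathcal P$ has Gaussian measure at least $(1-S/L)^{cL}\ge e^{-c'S}$ in $E$. As in [Ro], Gaussian concentration then gives $\mathbb E\operatorname{dist}^2(g,\mathcal P)\le cS$. Therefore
$$\sqrt{\delta(\mathcal C)}\le\tau\|q_0\|+c\sqrt S\le(1+6\eta)\sqrt{S\log(L/S)}.$$

**Lower bound.** Add at least $\eta L/2$ points $\nu'_j$ so that all points are separated by $1/(\eta L)$. For $q\in\mathcal C^\circ$ with level $\tau$,
$$(1+\eta)\|g-q\|^2\ge\sum_k|\hat g(\nu_k)-\tau u_k|^2+\sum_j(|\hat g(\nu'_j)|-\tau)_+^2.$$
Let $\tau_0^2=(1-\eta)\log(L/S)$. The next two estimates hold with probability tending to one as $\lambda\to\infty$.

Since $\mathbb E\sum_k|\hat g(\nu_k)|^2=S$, the first sum is at least $(1-\eta)S\tau_0^2$ for all $\tau\ge\tau_0$.

At $\tau=\tau_0$, the second sum has mean at least $\frac12\eta Le^{-(\tau_0+1)^2}\ge S(L/S)^{\eta/2}$, and its square root is 2-Lipschitz in $g$. It is therefore at least $S\tau_0^2$ for all $\tau\le\tau_0$.

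Thus $\delta(\mathcal C)\ge(1-4\eta)S\log(L/S)$. Choosing $\eta$ small proves the estimate. The recovery statement follows from Theorem 1 with $b+1$ in place of $b$. ∎

## 6 Proof of Theorem 3

By averaging over the sphere, there is a fixed unit vector $e$ such that $\|P_{\ker A}e\|^2\ge1-\rho-o(1)$ with high probability. For each kernel with this property, write
$$\frac{P_{\ker A}e}{\|P_{\ker A}e\|^2}=e+v_A,\qquad v_A\perp e,\qquad\|v_A\|^2\le\frac\rho{1-\rho}+o(1).$$
Let $\mathcal C$ be the cone generated by the vectors $e+v_A$. It meets each of these kernels nontrivially.

A spherical cap of angular radius $\phi<\pi/2$ has measure at most $\sin^{n-1}\phi$. Choose $\sin\phi=e^{-K-1}$ and let $t=\max_A\langle g,v_A\rangle_+$. A union bound gives
$$\mathbb Et^2\le(a+o(1))n,\qquad a=\frac{\rho\cos^2\phi}{1-\rho}.$$
The vector $(g-\langle g,e\rangle e-te)/(1+a)$ lies in $\mathcal C^\circ$. Its expected squared distance from $g$ is at most $(a/(1+a)+o(1))n$. Since $a/(1+a)<\rho$, the theorem follows. ∎

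## Appendix A: Coordinatewise iterations

We need a Gaussian approximation for iterations driven by $Q$. Results of this kind for a fixed number of steps appear in [DSL, WZF]. Here the number of steps grows, and we need a rate.

Call a quantity *tame* if it is at most $\exp((\log\ell)^c)$ for some constant $c$. Tame quantities are $n^{o(1)}$, and they remain tame when raised to a power $O(\log\ell)$. The symbol $\Lambda$ denotes a tame quantity that may change between occurrences.

Let $T=O(\log\ell)$. Each coordinate $j$ carries an independent standard Gaussian vector $a_j\in\mathbb F\times\mathbb R^{O(T)}$, with first component $\gamma_j$. A phase $\omega\in\mathbb T$ acts on $(y_1,\dots,y_t;a)$ by multiplying $\gamma$ and every $y_s$. A function is *invariant* if this action preserves it, and *equivariant* if the action multiplies it by $\omega$. We write $\partial_s$ for the derivative in $y_s$, in the Wirtinger sense when $\mathbb F=\mathbb C$.

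Let $\psi_0,\dots,\psi_{T-1}$ be equivariant functions, with a common tame bound on their derivatives of orders 0 through 4. Applying them coordinatewise, define
$$x_t=\psi_t(y_1,\dots,y_t;a),\qquad y_{t+1}=Qx_t. \tag{8}$$
The *Gaussian model* is the centered Gaussian vector $Y=(Y_1,\dots,Y_T)$, independent of $a$, defined recursively by
$$\mathbb E\,\bar Y_{s+1}Y_{t+1}=v\,\mathbb E\,\overline{\psi_s(Y;a)}\,\psi_t(Y;a).$$

**Lemma 4.** *Suppose that $|\mathbb E\partial_s\psi_t(Y;a)|\le1/n$ for all $s\le t$. Then $\mathbb E\|y_t\|_\infty\le\Lambda$. For every invariant $\varphi$ with tame derivatives of orders 0 through 3,*
$$\mathbb E\Big|\frac1n\sum_j\varphi(y_{1,j},\dots,y_{T,j};a_j)-\mathbb E\varphi(Y;a)\Big|\le\frac\Lambda{\sqrt n}.$$

*Proof.* All variables are smooth functions of the Gaussian vector $(r,a)$. For any such function $Z$ and $q\ge2$ we have [Pi]
$$\|Z-\mathbb EZ\|_{L^q}\le c\sqrt q\,\big\|\,\|\nabla Z\|\,\big\|_{L^q}. \tag{9}$$

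**Step 1: Symmetries.** Three operations preserve the law of $(r,a)$:

- multiplying all $\gamma_j$ by one phase;
- translating the index of $a_j$;
- multiplying $(\gamma_j)$ by a character and shifting the index of $r_p$ correspondingly.

They multiply every $x_t$ and $y_t$ by the same phase, translation or modulation operator, respectively. Hence these vectors have mean zero, and the law of $(y_{\cdot,j};a_j)$ does not depend on $j$. A real-linear operator that commutes with all three families of operators is a scalar multiple of $I$.

**Step 2: Derivative bounds.** Let $J_t$ be the maximum of 1 and the operator norms of the derivatives of $x_s,y_s$, $s\le t$, with respect to $(r,a)$. The chain rule gives $J_0\le\Lambda$ and $J_{t+1}\le\Lambda(J_t+\|Ux_t\|_\infty)$.

For $\ell\le q\le\ell^{O(1)}$, (9) bounds the $L^q$-norms of $\|Ux_t\|_\infty$ and $\|y_t\|_\infty$ by $c\sqrt q\,\|J_t\|_{L^q}$. By induction all these norms are tame.

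Let $e_t$ be the supremum of $|\mathbb E\varphi(y_{\cdot,j};a_j)-\mathbb E\varphi(Y;a)|$ over real invariant functions of $(y_1,\dots,y_t;a)$ with derivatives of orders 0 through 3 bounded by 1. Then $e_0=0$. We will prove
$$e_t\le\Lambda\mu,\qquad\mu=e_{t-1}+n^{-1/2}, \tag{10}$$
with one tame $\Lambda$ for all $t$. Iteration then gives $e_T\le\Lambda/\sqrt n$. The empirical average in the lemma has gradient at most $\Lambda J_T/\sqrt n$, so (9) completes the proof.

**Step 3: Alternating products.** Fix $t$ and an equivariant $\vartheta(y_1,\dots,y_t;a)$ with derivatives of orders 0 through 2 bounded by 1. Put
$$c_s=\mathbb E\partial_s\vartheta(y_{\cdot,j};a_j),\qquad\tilde\vartheta=\vartheta-\sum_sc_sy_s.$$

A *diagonal factor* is the real-linear diagonal operator obtained by differentiating one of $\psi_1,\dots,\psi_{t-1},\tilde\vartheta$ with respect to one $y_s$. The operations in Step 1 conjugate these factors and $Q$ by the corresponding operator. Thus the expectation of any product of them is scalar. For a single diagonal factor, this scalar has modulus at most $\Lambda\mu$, by the hypothesis and the definition of $e_{t-1}$. Also $\mathbb EQ=0$.

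Assign type one to diagonal factors and to the standard basis vectors. Assign type two to $Q$ and to the columns $u_p$ of $U^*$. In the complex case, include $i$ times each basis vector. An entry $\langle x,L_1\cdots L_kx'\rangle$ is *admissible* if types alternate along $x,L_1,\dots,L_k,x'$. Let $m_k$ be the largest modulus of an admissible entry with at most $k$ factors. Then $m_0\le n^{-1/2}$.

Consider an admissible entry with $1\le k\le2T$. We first bound its gradient. Differentiate the factor $L_i$ in a unit direction, and expand in the basis of its type.

- The coordinates contributed by the factors to its left are admissible entries, bounded by $m_{k-1}$.
- The differentiated factor is diagonal, and its diagonal has Euclidean norm at most $\Lambda J_T$.
- The vector to its right has norm at most $\Lambda$.

By Cauchy–Schwarz, the gradient is at most $\Lambda J_Tm_{k-1}$.

Next we bound its expectation. Write $\mathbb EL_1\cdots L_k=\omega_0I$.

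- If $k$ is even, $x$ and $x'$ have different types, so the expectation is at most $\Lambda/\sqrt n$.
- If $k=1$, then $|\omega_0|\le\Lambda\mu$.
- If $k\ge3$ is odd, compute $\omega_0$ as a diagonal entry in the basis of the type shared by $L_1$ and $L_k$. Removing these two factors leaves admissible entries, so $|\omega_0|\le\Lambda\,\mathbb Em_{k-2}$.

There are at most $n^3$ admissible entries. For $\ell\le q\le\ell^{O(1)}$, (9) and Hölder's inequality give
$$\|m_k\|_{L^q}\le\Lambda(\mu+\|m_{k-1}\|_{L^{2q}}).$$
Since $2^{2T}=\ell^{O(1)}$, we conclude that $\|m_{2T}\|_{L^\ell}\le\Lambda\mu$.

**Step 4: Stein's identity.** We have
$$\partial_{r_p}y_{s+1}=Q\,\partial_{r_p}x_s+\xi_p'\,(Ux_s)_p\,u_p.$$
Expand this recursion. The derivatives in $r_p$ of $(Ux_s)_p$, $s<t$, and of $(U\tilde\vartheta)_p$ become tame sums of admissible entries, multiplied by terms $\xi'_p(Ux_{s'})_p$. Their $L^4$-norms are therefore at most $\Lambda\mu$. The variables themselves have tame $L^4$-norms by (9).

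For a centered function $\chi$ of $r_p$, Poincaré's inequality in that variable gives $|\mathbb E\chi Z|\le\|\chi\|_{L^2}\|\partial_{r_p}Z\|_{L^2}$. Use $(Uy_s)_p=\xi_p(Ux_{s-1})_p$, take $\chi=\xi_p$ and $\chi=\xi_p^2-v$, and sum over $p$. For $s,s'\le t$ this gives
$$|\mathbb Ey_s^*\tilde\vartheta|\le\Lambda\mu n,\qquad|\mathbb Ey_s^*y_{s'}-v\,\mathbb Ex_{s-1}^*x_{s'-1}|\le\Lambda\mu n.$$
By the definition of $e_{t-1}$, $(v/n)\mathbb Ex_{s-1}^*x_{s'-1}$ is within $\Lambda\mu$ of $\mathbb E\bar Y_sY_{s'}$. Hence, with $\vartheta$ evaluated at coordinate $j$,
$$\Big|\mathbb E\,\bar y_{s,j}\vartheta-\sum_{s'}\mathbb E[\bar Y_sY_{s'}]\,\mathbb E\partial_{s'}\vartheta\Big|\le\Lambda\mu. \tag{11}$$

We finish with the generator form of Stein's method [Ba]. Put $\varphi_\tau(y;a)=\mathbb E_Y\varphi(e^{-\tau}y+\sqrt{1-e^{-2\tau}}\,Y;a)$, and let $\vartheta_s$ be its $\mathbb F$-valued gradient in $y_s$. This gradient is equivariant, with derivatives of orders 0 through 2 bounded by $\Lambda e^{-\tau}$. Moreover,
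$$\frac{d\varphi_\tau}{d\tau}=\operatorname{Re}\sum_s\Big(\sum_{s'}\mathbb E[\bar Y_sY_{s'}]\,\partial_{s'}\vartheta_s-\bar y_s\vartheta_s\Big).$$
Applying (11) and integrating over $\tau\in(0,\infty)$ proves (10). ∎

## Appendix B: Proof of Lemma 1

Fix $z_0$ with $\|z_0\|_\infty\le\ell$. We show that, with high probability uniformly in $z_0$,
$$\langle z_0,h\rangle\le\ell^c\eta\sqrt n\quad\text{for all }h\in\mathcal K, \tag{12}$$
where $c$ does not depend on $B$. This suffices. Taking $z_0=g$, Fubini's theorem bounds the median of $\sup_{h\in\mathcal K\cup\{0\}}\langle g,h\rangle$ for most matrices, and the mean is within $O(1)$ of the median.

We use the divergence-free form of the projection, as in orthogonal and vector message passing [MP, RSF]:
$$F(z)=\frac{P_{\mathcal C}z-\alpha z}{1-\alpha}.$$
This map is positively homogeneous and $2/\theta$-Lipschitz. Since $z-P_{\mathcal C}z$ lies in $\mathcal C^\circ$ and is orthogonal to $P_{\mathcal C}z$,
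$$\langle F(z),h\rangle\ge\langle z,h\rangle\ \ (h\in\mathcal C),\qquad\mathbb E\|F(g)\|^2=\frac{\alpha n}{1-\alpha},\qquad\mathbb Eg^*F(g)=0. \tag{13}$$
In the complex case, the imaginary part of the last identity follows by differentiating the constant function $t\mapsto\mathbb E\|P_{\mathcal C}(e^{it}g)\|^2$.

By (6) and (13), the map $z\mapsto V^*QVF(z)$ barely decreases $\langle z,h\rangle$ for $h\in\mathcal K$. By (5), it should contract Gaussian vectors. We cannot apply Lemma 4 directly, because $F$ does not act coordinatewise.

Instead we construct two families of arrays. The first respects $F$ and the second respects $Q$. The method of types [CK] then shows that almost every permutation nearly matches an array of the first family to one of the second.

### Step 1: Arrays that respect $F$

Choose $T=O(\log\ell)$ with $(1-\varepsilon/5)^{T-1}\le\eta^2$. Let $(g_1,\dots,g_T)$ be an $n\times T$ array with i.i.d. centered Gaussian rows. Put $F_0=z_0$ and $F_t=F(g_t)$, and define the row covariance recursively by
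$$\Sigma_{s+1,t+1}=\mathbb E\,\bar g_{s+1,j}\,g_{t+1,j}=\frac vn\,\mathbb EF_s^*F_t+\eta^2\mathbf 1_{s=t}.$$
Then $\Sigma\succeq\eta^2I$ and $\Sigma_{11}\le v\ell^2+1$. By (5) and (13), $\Sigma_{t+1,t+1}\le(1-\varepsilon/5)\Sigma_{tt}+\eta^2$.

By (4) and Gaussian concentration, we can choose $K=\ell^{c}$, with $c$ independent of $B$, so that with high probability all entries of all $g_t,F_t$ are at most $K/10$. We can also ensure $\Sigma_{tt}\le K^2/\ell^2$ and $\Sigma_{TT}\le K^2\eta^2/\ell^2$. In the rest of this appendix, exponents written as $O(1)$ may depend on $B$.

Put $\zeta=\exp(-(\log\ell)^3)$. Let $[\cdot]$ round real and imaginary parts to the nearest point of $\zeta\mathbb Z\cap[-K,K]$. A *transcript* is an array
$$(X_0,Z_1,X_1,\dots,X_{T-1},Z_T)$$
with $n$ rows and entries in this alphabet. The number $N_*$ of possible rows is tame. The *type* of a transcript is the empirical distribution of its rows. Distances between distributions are measured in total variation.

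Consider the random transcript $X_0=[z_0]$, $Z_t=[g_t]$, $X_t=[F(Z_t)]$, with type $\nu$. Define a second distribution $\nu_\Sigma$ on rows as follows. Round a Gaussian row of covariance $\Sigma$ to obtain its $Z$-entries. Then draw each $X$-entry from the conditional law under $\nu$ given the preceding entries, using the value 0 when that law is undefined.

With high probability the following hold.

**(a)** $\|X_t-F(Z_t)\|\le\eta\sqrt n$ for $1\le t<T$, and $\|Z_T\|\le K\eta\sqrt n$.

**(b)** The quantities $v\mathbb E_\nu\bar X_sX_t+\eta^2\mathbf 1_{s=t}-\Sigma_{s+1,t+1}$ and $\mathbb E_\nu\bar Z_sX_t$, for $s\le t$, have modulus at most $\ell^{O(1)}\zeta$.

**(c)** The distance between $\nu$ and $\nu_\Sigma$ is at most $\zeta$.

Indeed, $Z_t$ and $X_t$ are within $\ell^{O(1)}\zeta\sqrt n$ of $g_t$ and $F_t$, which gives (a). The normalized inner products of the latter vectors have variance at most $\ell^{O(1)}/n$ by (9). Regressing $g_s$ on $g_t$ and using (13) gives $\mathbb Eg_s^*F_t=0$. This proves (b).

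For (c), condition on the columns preceding $Z_t$. These are functions of $Z_1,\dots,Z_{t-1}$. The entries of $Z_t$ are therefore independent, with exactly the conditional laws they have under $\nu_\Sigma$. Each $Z$-column adds at most $N_*/\sqrt n$ to the expected distance between the two distributions, and each $X$-column adds nothing.

There are at most $(n+1)^{N_*}$ types. We can thus fix a type $\nu$ such that the set $\mathcal S$ of these transcripts having type $\nu$ and obeying (a)–(c) has probability at least $e^{-\zeta n}$.

By the chain rule, write its entropy as $H(\nu)=H_X+H_Z$. Here $H_X$ and $H_Z$ sum the conditional entropies of the $X$- and $Z$-entries given all preceding entries. Each member of $\mathcal S$ has probability at most $e^{-nH_\nu(Z_1,\dots,Z_T)}\le e^{-nH_Z}$. Hence
$$\log|\mathcal S|\ge nH_Z-\zeta n. \tag{14}$$

### Step 2: A coordinatewise iteration with the same type

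In Appendix A, take $a=(\gamma,w_1,\dots,w_T,\epsilon_0,\dots,\epsilon_{T-1})$, with $w_t\in\mathbb F$ and $\epsilon_t\in\mathbb R$. Put $d=\gamma/|\gamma|$, and realize the matrix $D$ as $\operatorname{diag}(d_j)$. Define
$$z_t=\bar d\,y_t+\eta w_t,\qquad Z'_t=[z_t]\qquad(1\le t\le T).$$
To define $X'_t$, partition $\mathbb R$ into intervals whose Gaussian masses are the conditional probabilities under $\nu$ given the preceding entries. Select the value whose interval contains $\epsilon_t$.

These entries are piecewise constant functions of $(z,\epsilon)$. Let $\tilde X_t,\tilde Z_t$ be their convolutions with a smooth product mollifier supported in the cube of half-side $\zeta^{10}$. Set
$$\psi_t=\chi_t\,d\,\Big(\tilde X_t-\sum_{s\le t}c_{ts}\tilde Z_s\Big).$$
Here $\chi_t$ is a product of smooth cutoffs in $|\gamma|,|y_1|,\dots,|y_t|$. It equals 1 if $|\gamma|\ge\zeta^{10}$ and all $|y_s|\le K/2$. It vanishes if $|\gamma|\le\zeta^{10}/2$ or some $|y_s|\ge K$. For bounded coefficients $c_{ts}$, the functions $\psi_t$ are equivariant and have tame derivatives.

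Call a row *regular* if $|\gamma|\ge\zeta^{10}$, all $|y_s|\le K/2$, and every real coordinate of $(z,\epsilon)$ is farther than $\zeta^{10}$ from the endpoints of its interval. On regular rows, the cutoffs and the smoothing have no effect.

The variable $w_t$ is independent of $(y_t,\gamma)$, and $\epsilon_t$ is independent of the entries preceding $X'_t$. Each partition has at most $(3K/\zeta)^2$ intervals. Apart from the event that some $|y_s|>K/2$, a row is therefore irregular with probability at most $\zeta^7$. This holds both in (8) and in its Gaussian model.

In the Gaussian model, $(z_1,\dots,z_T)$ is independent of $\gamma$ and is Gaussian with covariance
$$\Sigma'_{s+1,t+1}=v\,\mathbb E\bar\psi_s\psi_t+\eta^2\mathbf 1_{s=t}.$$
Working in this model, choose recursively
$$c_{ts}=\mathbb E\partial_{z_s}\tilde X_t\big/\mathbb E\partial_{z_s}\tilde Z_s.$$

We check that these coefficients are well defined and small. Let $\kappa_t=\zeta+\max_{s,s'\le t}|\Sigma'_{ss'}-\Sigma_{ss'}|$, with $\kappa_0=\zeta$, and suppose $\kappa_t\le\sqrt\zeta$. The leading $t\times t$ block of $\Sigma'$ is then at least $\eta^2I/2$. By Pinsker's inequality and (c), the law of the entries through $X'_t$ is within $\ell^{O(1)}\kappa_t$ of the corresponding marginal of $\nu$.

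Gaussian integration by parts and (b) now give, for $s\le t$,
$$\sum_{s'\le t}\Sigma'_{ss'}\,\mathbb E\partial_{z_{s'}}\tilde X_t=\mathbb E\bar z_s\tilde X_t=O(\ell^{O(1)}\kappa_t),\qquad\mathbb E\partial_{z_s}\tilde Z_s=\frac{\mathbb E\bar z_s\tilde Z_s}{\Sigma'_{ss}}=1+o(1).$$
Thus $|c_{ts}|\le\ell^{O(1)}\kappa_t$. Using (b) again gives $\kappa_{t+1}\le\ell^{O(1)}\kappa_t$, with an exponent independent of $t$. Since $\ell^{O(T)}\zeta\le\zeta^{3/4}$, the induction continues through time $T$.

Consequently $|c_{ts}|\le\zeta^{2/3}$, and the row distribution in the Gaussian model is within $\zeta^{2/3}$ of $\nu$. Our choice of $c_{ts}$ makes $\mathbb E\partial_s\psi_t$ vanish, except for the contribution of the cutoffs in $y$. That contribution is at most $\Lambda e^{-c\ell^2}\le1/n$. Lemma 4 therefore applies.

### Step 3: Arrays that respect $Q$

Run (8) with these functions. Apply Lemma 4 to a smooth function that equals 1 when $\max_s|y_s|>K/2$ and vanishes when $\max_s|y_s|\le K/4$. With high probability, at most $n^{2/3}$ rows have some $|y_s|>K/2$, and $\max_t\|y_t\|_\infty\le n^{1/20}$. By Markov's inequality, at most $2\zeta^6n$ rows are irregular.

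The transcript $(X'_0,Z'_1,\dots,Z'_T)$ has the following properties with high probability.

**(d)** Its type is within $\sqrt\zeta$ of $\nu$.

**(e)** Outside a set of at most $\sqrt\zeta\,n$ rows, for every $t<T$,
$$Z'_{t+1}=\Big[D^*QD\Big(X'_t-\sum_sc_{ts}Z'_s\Big)+\eta w_{t+1}\Big].$$

**(f)** $\|Z'_{t+1}-D^*QDX'_t\|\le3\eta\sqrt n$ for every $t<T$.

For (d), apply Lemma 4 to $\chi_T$ times the mollified indicator of each of the $N_*$ possible rows. These functions sum to at most one, and they equal the indicators on regular rows.

For (e), the vector inside the brackets is within $\ell^{O(1)}\zeta^3\sqrt n$ of $z_{t+1}$, because the inputs to $Q$ differ only on irregular rows. At most $\ell^{O(1)}\zeta^2n$ coordinates of the difference exceed $\zeta^2$. Because of the independent term $\eta w_{t+1}$, the expected number of coordinates of $z_{t+1}$ within $\zeta^2$ of a rounding boundary is at most $\ell^{O(1)}\zeta n$. Markov's inequality gives (e).

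The same comparison gives $\|z_{t+1}-D^*QDX'_t\|\le2\eta\sqrt n$. Our bounds on the large entries of $y$ give $\|Z'_{t+1}-z_{t+1}\|\le2\zeta\sqrt n+O(n^{2/5})$. This proves (f).

Condition on $(r,\gamma,w)$, and let $\mathcal S'$ be the set of all transcripts obeying (d)–(f). With high probability, $\mathcal S'$ has conditional probability at least $1/2$.

The columns $X'_t$ are drawn using fresh variables $\epsilon_t$. A transcript of type $\nu'$ therefore has conditional probability at most
$$\prod_{j,t}\nu(X'_{t,j}\mid\text{preceding entries of row }j)\le e^{-nH_X(\nu')}.$$
Entropies of distributions at distance $x\le1/2$ on $N_*$ points differ by $O(x\log(N_*/x))$. Applying this to the $2T$ initial marginals and using (d), we obtain
$$\log|\mathcal S'|\ge nH_X-\zeta^{1/3}n. \tag{15}$$

### Step 4: Counting permutations

Count the triples $(\tau,\tau',\pi)$ with $\tau\in\mathcal S$, $\tau'\in\mathcal S'$ and $\pi$ a permutation, such that $\pi\tau$ and $\tau'$ differ in at most $\sqrt\zeta\,n$ rows.

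By (d), every pair $(\tau,\tau')$ admits such a permutation. It then admits a whole coset of the stabilizer of $\tau$, which has at least $n!\,e^{-nH(\nu)}$ elements. By (14) and (15), there are at least $n!\exp(-2\zeta^{1/3}n)$ triples.

Now fix $\pi$. Record the rows where $\pi\tau$ and $\tau'$ disagree or the identity in (e) fails, together with the contents of both arrays in those rows. There are at most $2\sqrt\zeta\,n$ such rows, and hence at most $\exp(\zeta^{1/3}n)$ possible records.

The record determines both transcripts. The column $X_0$ is fixed. Knowing $X_t$ gives $X'_t$. Then (e) gives $Z'_{t+1}$, which gives $Z_{t+1}$, and finally $X_{t+1}=[F(Z_{t+1})]$.

It follows that at least a fraction $\exp(-3\zeta^{1/3}n)$ of all permutations occur in some triple. The matrix $\Pi$ is independent of $(r,\gamma,w)$. Apply Lemma 3 with $u=\zeta^{1/10}$. With high probability there are $\tau\in\mathcal S$ and $\tau'\in\mathcal S'$ such that $\Pi\tau$ and $\tau'$ differ in at most $2un$ rows.

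All entries are bounded by $2K$, and $\|Q\|\le\ell^{O(1)}$. Thus (f) gives, for the columns of $\tau$,
$$\|Z_{t+1}-V^*QVX_t\|\le4\eta\sqrt n.$$
Let $h\in\mathcal K$. Combining this bound with (6), (13) and (a), we obtain
$$\langle X_t,h\rangle\le\langle Z_{t+1},h\rangle+(4+2K/\rho)\eta\sqrt n,\qquad\langle Z_t,h\rangle\le\langle X_t,h\rangle+\eta\sqrt n.$$
Chain these inequalities from $X_0=[z_0]$ to $Z_T$, and use $\|Z_T\|\le K\eta\sqrt n$. The result is
$$\langle z_0,h\rangle\le c\,(TK/\rho)\,\eta\sqrt n.$$
For large $n$ we have $T\le\ell$, and $K/\rho$ does not depend on $B$. This proves (12), and with it Lemma 1. ∎
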